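\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\sc Proof}:}{\hfill $\Box$\par\medskip}
\newcommand{\Z}{{\bf Z}}
\newcommand{\N}{{\bf N}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Sp}{{\mathcal S}}

\title{Combing automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Mapping class groups of surfaces are automatic, but for $n\geq 3$ the groups
$\Aut(F_n)$ and $\Out(F_n)$ are not. In 1996 Hatcher and Vogtmann used surgery
on arcs to comb the mapping class groups of bounded surfaces asynchronously.
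Surgery on spheres gave them isoperimetric inequalities for $\Aut(F_n)$ and
$\Out(F_n)$, but no such combing.

We prove that $\Aut(F_n)$ and $\Out(F_n)$ are asynchronously combable for every
$n$. So are the normalisers of their finite subgroups, and the outer
automorphism groups of non-elementary finitely generated virtually free groups.
The combings are boundedly asynchronous and have at most exponential length
functions, which for $\Aut(F_n)$ and $\Out(F_n)$, $n\geq3$, is best possible.
It follows that all these groups have linear filling length. The construction
also shows that every combinatorial ball in the spine of outer space is
contractible.
\end{abstract}
AMS subject classifications: 20F65, 20E36, secondary: 20F10, 20E08

\section{Introduction}
This article answers the following question: do the automorphism group
$\Aut(F_n)$ and the outer automorphism group $\Out(F_n)$ of a free group have
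asynchronous combings?

A combing assigns to each element of a group a path leading to it in the Cayley
graph, in such a way that two travellers heading for neighbouring elements can
stay a bounded distance apart. The combing is asynchronous if they are allowed
to adjust their speeds in order to do so. This is the geometric part of the
definition of an asynchronously automatic group (\cite{ECHLPT}); a survey can be
found in \cite{Rees}.

The question arises from the analogy with mapping class groups, which Mosher
proved to be automatic (\cite{Mosher}). Nothing so strong can hold for
$\Aut(F_n)$ or $\Out(F_n)$ when $n\geq 3$. Their Dehn functions are exponential,
by work of Bridson and Vogtmann and of Handel and Mosher (\cite{BV1,BV2,HM}), and
so they are not automatic, and have no combings of subexponential length.

The closest positive result is that of Hatcher and Vogtmann (\cite{HV}). They
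built paths in the spine of outer space by surgery on systems of spheres,
following \cite{Hatcher}, and deduced exponential upper bounds on the
isoperimetric functions of both groups in all dimensions. A variation of their
method, with arcs in place of spheres, gave an asynchronous combing for the
mapping class group of a bounded surface. As far as we know, the existence of
such a combing for $\Aut(F_n)$ and $\Out(F_n)$ has remained open since then.
The two situations differ in one respect that matters here. The points where a
system of arcs meets a fixed arc come in a linear order, which dictates the
order of the surgeries. The circles where a system of spheres meets a fixed
sphere are only partially ordered, and neighbouring systems may deal with them
in quite different orders.

We prove that both groups have boundedly asynchronous combings
(Theorem~\ref{main}). The proof applies equally to normalisers of finite
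subgroups, and hence to outer automorphism groups of virtually free groups
(Corollary~\ref{vfree}). We deduce that all these groups have linear filling
length (Corollary~\ref{FL}), which sharpens the exponential bound on the Dehn
function in \cite{HV}. We show also that all balls in the spine, and all its
Rips complexes, are contractible (Theorem~\ref{balls}). We do not know whether
the combings can be chosen to be regular languages, or to be synchronous.

Our construction resembles the straight-line combing $L_n$ of $\Z^n$, which is due to
Bridson (see \cite{Bridson1}), and from which Gilman, Holt and Rees built their
combings of nilpotent and polycyclic groups in \cite{GHR}. There every
coordinate keeps a timetable of its own, and a combing word is made by merging
the timetables against one clock. Consequently the combing commutes with the
deletion of coordinates, which is how \cite{GHR} reduces the study of $L_n$ to
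that of $L_2$. Now two vertices of the spine are adjacent exactly when one is
obtained from the other by deleting spheres. So a combing that commutes with the
deletion of spheres has the fellow traveller property. We produce one by giving
every sphere a surgery, and a time for that surgery, which do not depend on the
system containing it.

Several of our ingredients are well known. The surgery is that of
\cite{Hatcher,HV}, although we describe it without reference to 3-manifolds, in
the language of cuts and their corners developed by Dunwoody
(\cite{Dunwoody1,Dunwoody2}). Hilion and Horbez (\cite{HH}) and Clay, Qing and
Rafi (\cite{CQR}) have studied the geometry of surgery paths in the sphere graph,
where fellow travelling is known; but that graph is locally infinite, and
closeness in it gives no bound on distance in the group. Our results on
contractibility are related to the work of Hensel, Osajda and Przytycki
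(\cite{HOP}), who used surgery to establish dismantlability properties of the
sphere graph.

\section{Definitions and notations}
A connected graph carries its path metric $d$. A {\em $k$-path} is a finite
sequence of vertices whose consecutive entries are at distance at most $k$.
A {\em staircase} is a finite sequence of points of $\Z^2$, each obtained from
its predecessor by adding $(1,0)$, $(0,1)$ or $(1,1)$. Sequences
$u_0,\ldots,u_l$ and $v_0,\ldots,v_m$ of vertices {\em asynchronously
$C$-fellow-travel} if there is a staircase from $(0,0)$ to $(l,m)$ such that
$d(u_i,v_j)\leq C$ at each of its points $(i,j)$.

This relation is transitive, provided that we add the constants. For, given
staircases that match $u$ with $v$ and $v$ with $w$, we may repeat points in
them until both spend the same number of steps at each index of $v$. We then
forget the index of $v$.

Let $\Gamma$ be a group with a finite, inverse closed generating set $A$. We
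identify a word over $A$ with the sequence of vertices that it visits in the
Cayley graph, starting from $1$. An {\em asynchronous combing} of $\Gamma$ is a
choice of a word $w_g$ representing each $g\in\Gamma$ such that, for some $C$,
the words $w_g$ and $w_{ga}$ asynchronously $C$-fellow-travel for all
$g\in\Gamma$ and $a\in A$. It is {\em boundedly asynchronous} if, for some $M$,
the staircases can be chosen with at most $M$ points in any row or column. Up to
a change of constants, these are the definitions of \cite{GHR}, where staircases
are replaced by the graphs of increasing functions. The {\em length function}
of the combing sends $m$ to the greatest length $l(w_g)$ with $d(1,g)\leq m$.

The next result allows us to work in any convenient graph.

\begin{proposition}\label{transfer}
Let the finitely generated group $\Gamma$ be quasi-isometric to a connected
graph $K$ of bounded valence, with base vertex $o$. Suppose that for each vertex
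$v$ there is a 2-path $\sigma_v$ from $o$ to $v$ without repeated vertices, and
that $\sigma_u$ and $\sigma_v$ asynchronously 1-fellow-travel whenever $u$ and
$v$ are adjacent. Then $\Gamma$ has a boundedly asynchronous combing whose length
function is at most exponential.
\end{proposition}
\begin{proof}
Let $\alpha:\Gamma\to K$ and $\beta:K\to\Gamma$ be quasi-inverse
quasi-isometries, defined on vertices. For $g\in\Gamma$, form the sequence
consisting of $1$, then the image of $\sigma_{\alpha(g)}$ under $\beta$, then
$g$. Consecutive entries are a bounded distance apart, and we join them by
geodesics to obtain $w_g$. For $a\in A$, the distance from $\alpha(g)$ to
$\alpha(ga)$ is bounded. So, by transitivity, $w_g$ and $w_{ga}$ asynchronously
$C$-fellow-travel, with $C$ independent of $g$ and $a$.

Since $K$ has bounded valence, the fibres of $\beta$ have bounded size. As
$\sigma_{\alpha(g)}$ has no repetitions, it follows that the number of visits of
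$w_g$ to any ball of radius $C$ is at most some constant $M$. No row or column of
our staircases can therefore have more than $M$ points. Hence
$l(w_{ga})+1\leq M(l(w_g)+1)$, and the bound on the length function follows by
induction.
\end{proof}

\section{Combings governed by a common clock}\label{clock}
In the combing $L_n$ of \cite[Section 3]{GHR}, the word for
$(p_1,\ldots,p_n)$ is found by writing the $i$-th generator, or its inverse, at
each of the times $k/|p_i|$, $1\leq k\leq |p_i|$, with a fixed rule for ties.
What happens to one coordinate, and when, is independent of the other
coordinates. The combings in this section share that feature.

Let $\Sp$ be a set with a reflexive and symmetric relation, called {\em
compatibility}. A {\em system} is a finite set of pairwise compatible elements of
$\Sp$. Let $K$ be a set of systems, such that any system containing a member of
$K$ is itself in $K$. We order $K$ by inclusion. We regard it also as a graph, in
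which distinct comparable systems are adjacent, and as a simplicial complex,
whose simplices are the chains. Fix $\Sigma_0\in K$.

\begin{definition}\label{schedule}
A {\em schedule} for $(K,\Sigma_0)$ consists of a {\em weight} function
$i:\Sp\to\N$, a total order (`earlier than') on the elements of positive weight,
and a finite set $D(S)\subseteq\Sp$ for each $S$ of positive weight, subject to
the following conditions.
\begin{description}
\item[(S1)] The elements of $\Sigma_0$ have weight $0$, and are compatible with
all elements of weight $0$.
\item[(S2)] The sum of the weights of the elements of $D(S)$ is less than $i(S)$.
\item[(S3)] If $\Sigma\in K$, and $S$ is its earliest element of positive weight,
then $\Sigma\cup D(S)$ is a system and $(\Sigma\setminus\{S\})\cup D(S)\in K$.
\end{description}
\end{definition}
The weight of a finite subset of $\Sp$ is the sum of the weights of its elements.
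We do not require the elements of $D(S)$ to be later than $S$.

\begin{theorem}\label{paths}
If $(K,\Sigma_0)$ has a schedule, then for each $\Sigma\in K$ there is a 2-path
$\sigma_\Sigma$ from $\Sigma_0$ to $\Sigma$ without repeated vertices, such that
the paths to adjacent vertices asynchronously 1-fellow-travel. In particular,
$K$ is connected.
\end{theorem}
\begin{proof}
Define $\Phi:K\to K$ as follows. If $\Sigma$ has positive weight, and $S$ is its
earliest element of positive weight, put
\[ \Phi\Sigma=(\Sigma\setminus\{S\})\cup D(S). \]
If $\Sigma$ has weight $0$, put $\Phi\Sigma=\Sigma_0$. By (S3) or (S1),
$\Sigma\cup\Phi\Sigma$ is a system, and so lies in $K$. Thus
$d(\Sigma,\Phi\Sigma)\leq2$. By (S2), the weights of
$\Sigma,\Phi\Sigma,\Phi^2\Sigma,\ldots$ decrease strictly until they reach $0$.
So this sequence arrives at $\Sigma_0$ without repeating a vertex. We stop it
there, and let $\sigma_\Sigma$ be its reverse.

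Let $\Sigma\subseteq\Sigma'$. Starting from $(0,0)$, we build a staircase at each
point $(j,k)$ of which $\Phi^j\Sigma\subseteq\Phi^k\Sigma'$. Suppose that we have
reached $(j,k)$, that $\Phi^k\Sigma'$ has positive weight, and that $S$ is its
earliest element of positive weight. If $S\in\Phi^j\Sigma$, then $S$ is earliest
there too, so $\Phi^{j+1}\Sigma\subseteq\Phi^{k+1}\Sigma'$, and we move to
$(j+1,k+1)$. If $S\notin\Phi^j\Sigma$, then
$\Phi^j\Sigma\subseteq\Phi^{k+1}\Sigma'$, and we move to $(j,k+1)$. Eventually
$\Phi^k\Sigma'$ has weight $0$. Then so has $\Phi^j\Sigma$, and at most one
further step brings both sequences to $\Sigma_0$. Reversing the staircase gives
the result.
\end{proof}

A schedule can also be applied to many systems at once. We shall need this only
in Section~\ref{filling}. For maps $f,f'$ into $K$, we write $f\leq f'$ if
$f(x)\subseteq f'(x)$ for all $x$.

\begin{proposition}\label{contract}
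Suppose that $(K,\Sigma_0)$ has a schedule, and let $P$ be a finite subset of $K$
containing $\Sigma_0$. Then there are order-preserving maps
$f_0,\ldots,f_m:P\to K$, all fixing $\Sigma_0$, such that $f_0$ is the inclusion,
$f_m$ is constant, and consecutive maps are comparable and differ at only one
point of $P$.
\end{proposition}
\begin{proof}
Let $f:P\to K$ preserve order and fix $\Sigma_0$, and let $\Omega(f)$ be the union
of the systems $f(x)$. If $\Omega(f)$ has positive weight, let $S$ be its earliest
element of positive weight. Put $f^+(x)=f(x)\cup D(S)$ if $S\in f(x)$, and
$f^+(x)=f(x)$ otherwise, and put $f'(x)=f^+(x)\setminus\{S\}$. By (S3) these maps
take values in $K$. They preserve order and fix $\Sigma_0$, and
$f\leq f^+\geq f'$. By (S2), $\Omega(f')$ has smaller weight than $\Omega(f)$.
So, starting from the inclusion, we reach a map $f$ for which $\Omega(f)$ has
weight $0$. By (S1), $x\mapsto f(x)\cup\Sigma_0$ is then a map into $K$, and it
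lies above both $f$ and the constant map.

It remains to interpolate between order-preserving maps $f\leq h$, for which we
use a standard device from the theory of finite posets (see \cite{Stong}). Choose
$x$ maximal among the points where they differ, and change $f(x)$ to $h(x)$. The
new map still preserves order and lies below $h$, so we may repeat.
\end{proof}

\section{Cuts and the spine of outer space}\label{cuts}
In this section we describe the graphs to be combed. The description is
essentially standard, but we include the arguments that we depend on. Let
$F=F_n$, with $n\geq2$; for $n<2$ the groups in question are finite. We treat two
cases together:
\begin{description}
\item[(A)] $\Gamma=\Aut(F)$, and $X=F$;
\item[(O)] $\Gamma=\Out(F)$, and $X$ is the Cantor set $\partial F$ of ends of $F$.
\end{description}
Both $F$, by left translation, and $\Aut(F)$ act on $X$. We write $U^c$ for
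$X\setminus U$.

A {\em marked tree} is a tree $T$ on which $F$ acts freely with finite quotient,
subject to the following conventions. In case (A), $T$ has a base vertex $b$, we
identify $g\in X$ with $gb$, and vertices outside $X$ have valence at least 3. In
case (O), all vertices have valence at least 3, and we identify $X$ with the space
of ends of $T$ in the usual way. Each edge of $T$ divides $X$ into two non-empty
sets, its {\em halves}, and different edges give different partitions.

Let $\B$ be the Boolean algebra generated by the halves of the edges of the Cayley
tree of $F$. In case (A) it consists of the sets which are joined to their
complements by finitely many edges, and in case (O) of the clopen sets. These
descriptions are invariant under quasi-isometries. So $\B$ is preserved by $F$ and
$\Aut(F)$, and is generated by the halves of any marked tree.

A {\em cut} is a pair $\{U,U^c\}$ of non-empty members of $\B$, called its {\em
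sides}. Two cuts {\em cross} if each side of one meets each side of the other, and
otherwise they are {\em nested}. We use the same words for sides, and for edges of
a marked tree, when they apply to the associated cuts. A set of cuts is {\em full}
if it is a finite union of $F$-orbits, its members are pairwise nested, and their
sides generate $\B$. Let $\K$ be the collection of full sets of cuts, ordered by
inclusion.

\begin{lemma}\label{trees}
The full sets of cuts are precisely the sets of cuts defined by the edges of marked
trees.
\end{lemma}
\begin{proof}
The cuts of a marked tree clearly form a full set. Conversely, take a full set, and
let $U,V,Z$ be sides of its cuts. There is a finite subtree $Y$ of the Cayley tree
which meets every geodesic from $Z$ to $Z^c$. If $U\subseteq gZ\subseteq V$, then
$gY$ meets every geodesic from $U$ to $V^c$. In case (A) such a geodesic is finite.
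In case (O) there are two such geodesics with four distinct ends, and only finitely
many translates of $Y$ meet both. So there are only finitely many such $g\in F$.

It follows that cuts have finite, and hence trivial, stabilisers in $F$, and that
only finitely many sides lie between two given ones. By Dunwoody's theorem
(\cite[Theorem 2.1]{Dunwoody1}), a set of pairwise nested cuts with the latter
property is the edge set of a tree $T$, in such a way that sides correspond to
half-trees, and inclusion and complementation are respected. The group $F$ acts on
$T$ with finite quotient and trivial edge stabilisers.

Suppose that $g\neq1$ fixes a vertex $v$. Every cut has a side $U$ whose half-tree
does not contain $v$. Since no non-trivial power of $g$ fixes an edge at $v$, the
sets $g^kU$ are pairwise disjoint. In case (A), $U$ therefore contains at most one
power of $g$, and so every member of $\B$ meets $\langle g\rangle$ in a finite or
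cofinite subset. In case (O), $U$ contains neither of the two ends fixed by $g$, and
so no member of $\B$ separates them. Both conclusions are contradicted by the halves
of an edge on the axis of $g$ in the Cayley tree. So $F$ acts freely on $T$.

A point $x\in X$ orients each edge of $T$ towards the side containing $x$. No two
edges point away from each other, so all point towards one vertex or end $\rho(x)$.
The map $\rho$ is equivariant, and each side is the preimage of its half-tree (with
the ends included). In case (A), any two points of $X$ are separated by only finitely
many cuts. So if one value of $\rho$ were an end, then $\rho$ would be constant, which
it is not; we take $b=\rho(1)$. In case (O), $\rho$ is continuous, because sides are
clopen. Given $g\neq1$, choose $x$ such that neither $x$ nor $\rho(x)$ is a repelling
end of $g$. The limit of $g^kx$ shows that $\rho$ sends the attracting end of $g$ in
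$\partial F$ to its attracting end in $T$. Attracting ends are dense, so $\rho$ is the
usual identification. Finally, the conditions on valence hold because sides are
non-empty and distinct edges correspond to distinct cuts.
\end{proof}

A marked tree can be recovered from its cuts, and passing to a full subset collapses
edges. So in case (O) the complex $\K$ is the spine of outer space (\cite{CV}), with
separating edges allowed. In case (A) it is the analogue with a base point. The group
$\Gamma$ acts on $\K$ by changing markings. There are finitely many orbits of
vertices, since there are finitely many quotient graphs $F\backslash T$. Stabilisers
are finite, since they embed in the automorphism groups of those graphs. Each full set
has finitely many full subsets, so there are finitely many orbits of edges, and hence
$\K$ has bounded valence.

Now fix a marked tree $T_0$. For a side $U$ of any cut, let $C(U)$ be the set of edges
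of $T_0$ that cross $U$. This set is finite: $U$ is a Boolean combination of the halves
of the edges in some finite subtree, and any edge outside that subtree has a half lying
in $U$ or in $U^c$. If $E\subseteq C(U)$, then the halves of the edges in $E$ partition
$U$ into finitely many non-empty sets, which we call the {\em pieces of $U$ along $E$}.
When $E$ is a single edge there are two pieces. They correspond to the two spheres
produced by a surgery.

\begin{lemma}\label{pieces}
As $W$ runs through the pieces of $U$ along $E$, the sets $C(W)$ are disjoint subsets
of $C(U)\setminus E$.
\end{lemma}
\begin{proof}
Each piece $W$ consists of those points of $U$ which are vertices or ends of one
component $R$ of the forest $T_0\setminus E$. An edge outside $R$ has a half that misses
$W$. So $C(W)$ consists of edges of $R$, and it remains to show that each $f\in C(W)$
crosses $U$.

Let $H$ be a half of $f$. Then $H$ meets $W$, and hence meets $U$. It also contains a
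point $x\notin W$. If $x\in U$, then $x$ is separated from $R$ by some $e\in E$. The half
of $e$ containing $x$ then lies in $H$, and it meets $U^c$ because $e$ crosses $U$. So
$H$ meets $U^c$ in any case.
\end{proof}

\section{A schedule for the spine}\label{surgery}
Let $Q$ be a finite subgroup of $\Gamma$, and let $\K^Q$ be the set of its fixed points
in $\K$. This set is non-empty, by the realisation theorem, which states that every
finite subgroup of $\Out(F)$ or $\Aut(F)$ is induced by a group of automorphisms of a
finite graph, fixing a base point in the second case (\cite{Culler}). In case (A) let
$G=F\rtimes Q$, and in case (O) let $G$ be the preimage of $Q$ in $\Aut(F)$. Then $G$
contains $F$ with finite index, its action on $X$ extends that of $F$, and $\K^Q$
consists of the $G$-invariant full sets. The reader who is interested only in $\Gamma$
itself should take $Q=1$ and $G=F$.

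By a {\em sphere} we shall mean a $G$-orbit of cuts whose members are pairwise nested.
Two spheres are compatible if each cut of one is nested with each cut of the other. We
identify a member of $\K^Q$ with the set of its $G$-orbits. Then $\K^Q$ is a set of
systems of the kind considered in Section~\ref{clock}. The rest of this section proves
the following.

\begin{theorem}\label{exists}
For every $\Sigma_0\in\K^Q$, the pair $(\K^Q,\Sigma_0)$ has a schedule.
\end{theorem}

\subsection{Setting the clock}
Let $T_0$ be the marked tree of $\Sigma_0$. The group $G$ permutes its edges, with
finite stabilisers. Choose a sequence $x_1,x_2,\ldots$ in $X$ that meets every non-empty
member of $\B$, and put
\[ \mu(U)=\sum_{j\,:\,x_j\in U}3^{-j}. \]
For one edge $e$ in each $G$-orbit, let $\mu_e$ be the average of the translates of $\mu$
by the stabiliser of $e$. Extend this to all edges by the rule $\mu_{ge}(gU)=\mu_e(U)$.
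For every edge $e$, and all $U,V\in\B$,
\begin{equation}\label{mono}
V\subsetneq U\quad\mbox{implies}\quad\mu_e(V)<\mu_e(U).
\end{equation}

A {\em crossing} is a pair $(e,U)$, where $U$ is a side of a cut and $e\in C(U)$. Its
{\em time} is $\mu_e(U)$, which depends only on its $G$-orbit. We order the $G$-orbits of
crossings by their times, and break ties by a total order which is fixed once and for
all.

Let $S$ be the sphere containing the cut $\{U,U^c\}$. We define its weight to be
$i(S)=|C(U)|$. At most $2i(S)$ orbits of crossings involve sides of cuts in $S$. If
$i(S)>0$, choose the notation so that $(e,U)$ represents the earliest of these orbits,
and let
\[ E=\{f\in C(U) : (f,U)\mbox{ lies in the $G$-orbit of }(e,U)\}. \]
(When $Q=1$, $E$ is just $\{e\}$.) We define $D(S)$ to be the set of $G$-orbits of the
cuts $\{W,W^c\}$, where $W$ is a piece of $U$ along $E$. This does not depend on the
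representative $(e,U)$. Finally, we order the spheres of positive weight according to
their earliest orbits of crossings. Different spheres have no crossing in common, so this
is a total order.

None of these definitions refers to a system containing $S$.

\subsection{The earliest surgery can always be performed}
Let $\Sigma$ be any system of positive weight, let $S$ be its earliest sphere of positive
weight, and let $U$ and $E$ be as above.

\begin{lemma}\label{inner}
Let $V$ be a side of a cut in $\Sigma$, with $V\subsetneq U$. Then each $f\in E$ has a half
that misses $V$. Hence $V$ lies in a single piece of $U$ along $E$.
\end{lemma}
\begin{proof}
No crossing that involves a cut of $\Sigma$ has time less than $\mu_f(U)$. So, by
(\ref{mono}), $f$ does not cross $V$. But both halves of $f$ meet $U^c$, which lies in
$V^c$. So one of them misses $V$.
\end{proof}

\begin{lemma}\label{nested}
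The cuts belonging to the members of $\Sigma\cup D(S)$ are pairwise nested.
\end{lemma}
\begin{proof}
Let $W$ be a piece of $U$ along $E$. By $G$-invariance, it is enough to show that $W$ is
nested with every cut of $\Sigma$, and with every translate of a piece.

A cut of $\Sigma$ is nested with $U$, and so has a side $V$ with $V\supseteq U$ or
$V\subsetneq U$. In the first case $W\subseteq V$. In the second case $V$ is contained in $W$
or disjoint from it, by Lemma~\ref{inner}.

Now let $g\in G$, and let $W'$ be a piece of $U'=gU$ along $E'=gE$. Note that
Lemma~\ref{inner} applies also to $U'$ and $E'$. If $U'=U$, then $E'=E$, and $W$ and $W'$ are
equal or disjoint. If $U\cap U'=\emptyset$, then $W$ and $W'$ are disjoint. If
$U'\subsetneq U$, then $U'$, and hence $W'$, is contained in $W$ or disjoint from it. The case
$U\subsetneq U'$ is symmetric. Since $U$ and $U'$ are nested, the only remaining possibility
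is that
\[ (U')^c\subsetneq U\quad\mbox{and}\quad U^c\subsetneq U'. \]
In that case, by Lemma~\ref{inner}, each $f\in E$ has a half $H_f\subseteq U'$, and each
$f'\in E'$ has a half $H'_{f'}\subseteq U$.

We claim that $H_f\cap H'_{f'}=\emptyset$. As $f$ crosses $U$, both $H_f$ and its complement
meet $U^c$, and so both meet the complement of $H'_{f'}$. As $f'$ crosses $U'$, the set
$H'_{f'}$ meets $(U')^c$, and so meets the complement of $H_f$. Thus three of the four
intersections of a half of $f$ with a half of $f'$ are non-empty. Two edges of $T_0$ do not
cross, so the fourth is empty, as claimed.

Put
\[ Z=U^c\cup\bigcup_{f\in E}H_f,\qquad Z'=(U')^c\cup\bigcup_{f'\in E'}H'_{f'}. \]
By the claim and the inclusions above, $Z\cap Z'=\emptyset$. Now $Z^c$ is one of the pieces of
$U$, namely the one containing $(U')^c$, and the other pieces lie in $Z$. So either $W$ or
$W^c$ lies in $Z$. In the same way, either $W'$ or $(W')^c$ lies in $Z'$. Hence $W$ and $W'$
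are nested.
\end{proof}

We can now check Definition~\ref{schedule}. Lemma~\ref{nested}, applied to the system $\{S\}$,
shows that the members of $D(S)$ are spheres. A sphere has weight $0$ exactly when its cuts are
nested with all those of $T_0$, and this gives (S1). Lemma~\ref{pieces} gives (S2), since $E$ is
non-empty. For (S3), Lemma~\ref{nested} says that $\Sigma\cup D(S)$ is a system. Moreover $U$ is
the union of its pieces. So if the sides occurring in $\Sigma$ generate $\B$, then so do those
occurring in $(\Sigma\setminus\{S\})\cup D(S)$. Theorem~\ref{exists} is proved.

\section{Combings of automorphism groups}
\begin{theorem}\label{main}
The groups $\Aut(F_n)$ and $\Out(F_n)$ have boundedly asynchronous combings, with at most
exponential length functions. So do the normaliser and the centraliser of any finite subgroup
$Q$ of either group.
\end{theorem}
\begin{proof}
The first statement is the case $Q=1$ of the second. By Theorems~\ref{exists} and~\ref{paths},
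the graph $\K^Q$ is connected, and has paths of the kind required in Proposition~\ref{transfer}.
It has bounded valence, being a subgraph of $\K$.

The normaliser $N$ of $Q$ acts on $\K^Q$ with finite stabilisers. There are finitely many
$\Gamma$-orbits of pairs consisting of a vertex of $\K$ and a subgroup of its stabiliser, and an
element taking $(\Sigma,Q)$ to $(\Sigma',Q)$ lies in $N$. So $N$ has finitely many orbits on
$\K^Q$. Hence $N$ is finitely generated and quasi-isometric to $\K^Q$. The same holds for the
centraliser, which has finite index in $N$. Now apply Proposition~\ref{transfer}.
\end{proof}

A group with an asynchronous combing of length function $f$ has Dehn function at most of order
$mf(m)$ (\cite{Bridson2}). For $n\geq3$, the Dehn functions of $\Aut(F_n)$ and $\Out(F_n)$ are
exponential (\cite{BV2,HM}). So for these groups the exponential length function cannot be
improved.

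\begin{corollary}\label{vfree}
If $H$ is finitely generated and virtually free, but not virtually cyclic, then $\Out(H)$ has a
boundedly asynchronous combing, with at most exponential length function.
\end{corollary}
\begin{proof}
We use a known reduction to centralisers (see \cite{McCool}). Let $F$ be a characteristic free
subgroup of finite index in $H$, and let $Q$ be the image of $H/F$ in $\Out(F)$. Since $F$ has
trivial centre, $H$ can be identified with the group of pairs $(\phi,c)\in\Aut(F)\times H/F$
whose entries have the same image in $\Out(F)$.

Let $J$ be the subgroup of finite index in $\Aut(H)$ which acts trivially on $H/F$. An element of
$J$ that restricts to $\psi$ on $F$ must send $(\phi,c)$ to $(\psi\phi\psi^{-1},c)$. This formula
defines an automorphism of $H$ precisely when the outer class of $\psi$ centralises $Q$. So the
quotient of $J$ by the conjugations by elements of $F$ is isomorphic to the centraliser of $Q$.
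That quotient maps to $\Out(H)$ with finite kernel, and with image of finite index. Hence
$\Out(H)$ is finitely generated and quasi-isometric to $\K^Q$, and Proposition~\ref{transfer}
applies.
\end{proof}

\begin{corollary}
$\Aut(F_n)$ and $\Out(F_n)$ have asynchronous combings which are real-time languages.
\end{corollary}
\begin{proof}
By \cite[Proposition 2.1]{GHR}, a group with a recursively enumerable asynchronous combing has a
real-time one. So it is enough to arrange that $w_g$ can be computed from $g$.

Take $Q=1$, let $T_0$ be the Cayley tree, and let $x_1,x_2,\ldots$ be an effective enumeration of
$F$, or of its eventually periodic ends. Members of $\B$ have finite descriptions, from which
Boolean operations, images under automorphisms and the sets $C(U)$ can be computed. A cut
determines a finite non-empty set of edges of $T_0$, equivariantly: in case (A) those joining its
sides, and in case (O) those having a half which is maximal among the halves lying in one side.
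So we can decide whether two cuts lie in the same $F$-orbit.

To compare two crossings, translate them so that their edges are orbit representatives. If the
resulting sides differ, the first $x_j$ in their symmetric difference decides which is earlier. If
they agree, use a fixed order on the representative edges. Thus the map $\Phi$ of
Theorem~\ref{paths} is computable. In Proposition~\ref{transfer}, take $\alpha(g)=g\Sigma_0$, and
let $\beta(\Sigma)$ be the first $g$, in some effective enumeration, for which $g^{-1}\Sigma$ lies
in a fixed finite set of orbit representatives. The connecting geodesics can be found because
$\Gamma$ has soluble word problem.
\end{proof}

The real-time combing is obtained by padding words, and we do not claim that it is still boundedly
asynchronous.

\section{Filling loops and spheres}\label{filling}
The {\em filling length} of a finite presentation sends $m$ to the least $k$ with the following
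property: every word of length at most $m$ that represents the identity can be converted to the
empty word, by applying relators and inserting or deleting inverse pairs, without its length ever
exceeding $k$. It bounds the isodiametric function from above, and the Dehn function is at most
exponential in it (see \cite{Riley}).

\begin{corollary}\label{FL}
The groups of Theorem~\ref{main} and Corollary~\ref{vfree} have linearly bounded filling length,
and hence satisfy linear isodiametric inequalities.
\end{corollary}
\begin{proof}
This holds for every asynchronously combable group, by an argument of Gersten (see \cite{Riley})
which we recall. We may assume that $w_1$ is empty. Let $1=g_0,g_1,\ldots,g_m=1$ be a loop in the
Cayley graph. By repeating entries, as in the proof of transitivity in Section~2, we turn the paths
$w_{g_j}$ into sequences of a common length, such that corresponding entries of neighbouring
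sequences are at most $C$ apart. Joining these entries by geodesics gives, at each stage, a loop at
$1$ of length at most $Cm$. The first loop is trivial, and the last can be taken to be the given
one. Consecutive loops differ by $m$ cells of perimeter at most $2C+2$. If we cross these cells one
at a time, the length exceeds $Cm$ by at most a constant.
\end{proof}

In the spine itself there is an exact statement, valid in all dimensions. Recall that the {\em Rips
complex} of a graph, with parameter $r$, has a simplex for each finite set of vertices of diameter
at most $r$.

\begin{theorem}\label{balls}
Let $\K$ be the spine for $\Aut(F_n)$ or $\Out(F_n)$, as in Section~\ref{cuts}, with the path metric
of its 1-skeleton, and let $r\geq1$.
\begin{description}
\item[(a)] For every vertex $\Sigma_0$, the subcomplex spanned by the vertices within distance $r$ of
$\Sigma_0$ is contractible.
\item[(b)] The Rips complex of $\K$ with parameter $r$ is contractible.
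\end{description}
\end{theorem}
\begin{proof}
By Theorem~\ref{exists}, we may use Proposition~\ref{contract} with any base vertex. An
order-preserving map $P\to\K$ does not increase the length of any edge path in $P$.

For (a), let $P$ be the ball in question. Each of its points is joined to $\Sigma_0$ by a path in $P$
of length at most $r$, and the maps $f_j$ fix $\Sigma_0$. So they send $P$ into $P$. Comparable
order-preserving maps of a poset induce homotopic maps of its complex of chains. Hence the identity
map of the ball is homotopic to a constant.

For (b), let $L$ be a finite subcomplex of the Rips complex, and take $\Sigma_0$ in $L$. Let $P$ be a
finite set containing a geodesic between each pair of vertices of $L$. Then the $f_j$ do not increase
distances between vertices of $L$, and so define simplicial maps from $L$ to the Rips complex. The maps
$f_j$ and $f_{j+1}$ differ at only one point, where their values are adjacent. So for each simplex
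$\Delta$ of $L$ the set $f_j(\Delta)\cup f_{j+1}(\Delta)$ has diameter at most $r$, and the two maps are
homotopic. Thus the inclusion of every finite subcomplex is null-homotopic, and the result follows from
Whitehead's theorem.
\end{proof}

In particular, a simplicial sphere of any dimension in $\K$, whose vertex set has diameter $r$, can be
contracted inside the ball of radius $r$ about any one of its vertices.

\begin{thebibliography}{99}
\bibitem{Bridson1} M.R. Bridson, Combings of semidirect products and 3-manifold groups,
{\em Geom. Funct. Anal.} 3 (1993), 263--278.
\bibitem{Bridson2} M.R. Bridson, On the geometry of normal forms in discrete groups,
{\em Proc. London Math. Soc.} 67 (1993), 596--616.
\bibitem{BV1} M.R. Bridson and K. Vogtmann, On the geometry of the automorphism group of a free
group, {\em Bull. London Math. Soc.} 27 (1995), 544--552.
\bibitem{BV2} M.R. Bridson and K. Vogtmann, The Dehn functions of $\Out(F_n)$ and $\Aut(F_n)$,
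{\em Ann. Inst. Fourier} 62 (2012), 1811--1817.
\bibitem{CQR} M. Clay, Y. Qing and K. Rafi, Uniform fellow traveling between surgery paths in the
sphere graph, {\em Algebr. Geom. Topol.} 17 (2017), 3751--3778.
\bibitem{Culler} M. Culler, Finite groups of outer automorphisms of a free group,
{\em Contemp. Math.} 33 (1984), 197--207.
\bibitem{CV} M. Culler and K. Vogtmann, Moduli of graphs and automorphisms of free groups,
{\em Invent. Math.} 84 (1986), 91--119.
\bibitem{Dunwoody1} M.J. Dunwoody, Accessibility and groups of cohomological dimension one,
{\em Proc. London Math. Soc.} 38 (1979), 193--215.
\bibitem{Dunwoody2} M.J. Dunwoody, Cutting up graphs, {\em Combinatorica} 2 (1982), 15--23.
\bibitem{ECHLPT} D.B.A. Epstein, J.W. Cannon, D.F. Holt, S.V.F. Levy, M.S. Paterson and
W.P. Thurston, {\em Word processing in groups}, Jones and Bartlett, 1992.
\bibitem{GHR} R.H. Gilman, D.F. Holt and S. Rees, Combing nilpotent and polycyclic groups,
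{\em Internat. J. Algebra Comput.} 9 (1999), 135--155; arXiv:math/9901088.
\bibitem{HM} M. Handel and L. Mosher, Lipschitz retraction and distortion for subgroups of
$\Out(F_n)$, {\em Geom. Topol.} 17 (2013), 1535--1579.
\bibitem{Hatcher} A. Hatcher, Homological stability for automorphism groups of free groups,
{\em Comment. Math. Helv.} 70 (1995), 39--62.
\bibitem{HV} A. Hatcher and K. Vogtmann, Isoperimetric inequalities for automorphism groups of free
groups, {\em Pacific J. Math.} 173 (1996), 425--441.
\bibitem{HOP} S. Hensel, D. Osajda and P. Przytycki, Realisation and dismantlability,
{\em Geom. Topol.} 18 (2014), 2079--2126.
\bibitem{HH} A. Hilion and C. Horbez, The hyperbolicity of the sphere complex via surgery paths,
{\em J. Reine Angew. Math.} 730 (2017), 135--161.
\bibitem{McCool} J. McCool, The automorphism groups of finite extensions of free groups,
{\em Bull. London Math. Soc.} 20 (1988), 131--135.
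\bibitem{Mosher} L. Mosher, Mapping class groups are automatic, {\em Ann. of Math.} 142 (1995),
303--384.
\bibitem{Rees} S. Rees, Hairdressing in groups: a survey of combings and formal languages,
{\em Geom. Topol. Monogr.} 1 (1998), 493--509.
\bibitem{Riley} T.R. Riley, Filling functions, in {\em The geometry of the word problem for finitely
generated groups}, Birkh\"auser, 2007; arXiv:math/0603059.
\bibitem{Stong} R.E. Stong, Finite topological spaces, {\em Trans. Amer. Math. Soc.} 123 (1966),
325--340.
\end{thebibliography}
\end{document}
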